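\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Ls}{\mathrm L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\ee}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ends}{ends}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Multiplicity of eigenvalues for fractional Dirichlet problems:\\
the threshold $n+2s=3$}
\author{Claude}
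\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Cheng, the multiplicity of the $k$-th Dirichlet eigenvalue of the Laplacian in a plane domain is bounded in terms of $k$ alone. We determine all the dimensions $n$ and orders $s\in(0,1)$ for which the restricted fractional Laplacian has this property. If $n+2s<3$, the multiplicity is at most $C(n,s)k$ in every bounded open set and for every bounded potential. The estimate extends to a general class of operators with measurable kernels, which contains the censored fractional Laplacian. Its proof makes no use of nodal sets.

If $n+2s\ge3$, we show that finitely many eigenvalues, of which only the first has to be simple, can be prescribed up to a common additive constant on a smooth domain diffeomorphic to a ball. Thus, in the plane, Cheng's theorem holds for $0<s<1/2$ and fails for $1/2\le s<1$, even though it holds again at $s=1$.
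\end{abstract}

\tableofcontents

\section{Introduction}

For the classical Laplacian, the possible multiplicities of eigenvalues depend sharply on the dimension. In dimension two, Cheng \cite{Cheng} bounded the multiplicity of the $k$-th eigenvalue in terms of $k$ and the topology. Besson \cite{Besson} and Nadirashvili \cite{Nadirashvili} obtained bounds that are linear in $k$, such as $2k-1$ for a smooth simply connected plane domain. On manifolds of dimension at least three, Colin de Verdi\`ere \cite{CdV86,CdV87} showed that no bound exists, and that a finite part of the spectrum can be prescribed. The Steklov problem obeys the same alternative \cite{Jammes,KKP}. Recent results for the Laplacian in Euclidean domains can be found in \cite{CLZ1,CLZ2}.

The two-dimensional bounds rest on Courant's nodal domain theorem and on plane topology. This route is closed for the restricted fractional Laplacian: for every $s\in(0,1)$, a second eigenfunction in a smooth simply connected plane domain can have arbitrarily many nodal domains \cite{Nodal}. One may count instead the nodal domains of the extension to a half-space, as in the work of Ba\~nuelos and Kulczycki \cite{BK}, but for a plane domain that half-space is three-dimensional.

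The available information on fractional multiplicities concerns special or generic situations. All the eigenvalues of an interval are simple, and those of a smooth domain become simple after a small perturbation \cite{FGMP,Kwasnicki}. The second eigenfunctions of a ball are not radial \cite{FFTW,BBDG}, and the radial eigenvalues of balls and annuli are simple for a class of monotone potentials \cite{FW}. In the examples of \cite{Nodal} the second eigenvalue is simple too. To our knowledge, it was not known for any $s\in(0,1)$ whether the multiplicity of the second eigenvalue is bounded among plane domains. We settle this question for all eigenvalues, orders and dimensions.

\subsection{General eigenvalue problem}

Let $\Omega\subset\R^n$ be a non-empty bounded open set, let $s\in(0,1)$, and put
\[
 p=n+2s .
\]
All functions are real-valued. We study the equation $\Ls u=\lambda u$, where $\Ls$ is the self-adjoint operator associated with a form
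\begin{equation}\label{eq:form}
 \cE(u,v)=\frac12\int_\Omega\int_\Omega\big(u(x)-u(y)\big)\big(v(x)-v(y)\big)J(x,y)\dd x\dd y+\int_\Omega Vuv\dd x .
\end{equation}
The boundary condition is encoded in the form domain $\cF$, a dense subspace of $L^2(\Omega)$. We write $\cE(u)=\cE(u,u)$, and likewise for other forms. The eigenvalues $\lambda_1\le\lambda_2\le\cdots$ are repeated according to multiplicity, and $\mult(\lambda_k)=\dim\ker(\Ls-\lambda_k)$.

The model is the Restricted Fractional Laplacian (RFL), for which
\begin{equation}\label{eq:RFL}
 \cE(u)=\frac12\int_{\R^n}\int_{\R^n}\big(u(x)-u(y)\big)^2K(x-y)\dd x\dd y,\qquad K(x)=c_{n,s}|x|^{-p},
\end{equation}
and $\cF=\{u\in H^s(\R^n):u=0\text{ a.e. outside }\Omega\}$. Here $c_{n,s}$ is the usual normalising constant. We denote its eigenvalues by $\lambda_k(\Omega)$.

\subsection{Assumptions, main results and plan}

We make three assumptions, which are checked for the usual operators in Section~\ref{sec:examples}.
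\begin{itemize}
\item[(H$_1$)] The kernel $J$ is symmetric and measurable, and $\Lambda^{-1}\le|x-y|^pJ(x,y)\le\Lambda$ in $\Omega\times\Omega$.
\item[(H$_2$)] The potential $V$ is measurable and bounded below, the form $(\cE,\cF)$ is closed, and the embedding $\cF\subset L^2(\Omega)$ is compact.
\item[(H$_3$)] If $u\in\cF$ and $\chi$ is bounded and Lipschitz on $\R^n$, then $|u|\in\cF$ and $\chi u\in\cF$.
\end{itemize}
The first result covers $n=1$ with $0<s<1$, and $n=2$ with $0<s<1/2$.

\begin{theorem}\label{thm:upper}
Let $n+2s<3$ and assume \textup{(H$_1$)--(H$_3$)}. There is a constant $C$, depending only on $n$, $s$ and $\Lambda$, such that
\[
 \mult(\lambda_k)\le Ck\qquad\text{for every }k\ge1 .
\]
\end{theorem}

The constant is independent of the potential and of the shape, topology and regularity of $\Omega$. In all the remaining cases the conclusion fails, already for the RFL without a potential.

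\begin{theorem}\label{thm:prescribe}
Let $n+2s\ge3$, $N\ge2$ and $0=a_1<a_2\le\dots\le a_N$. For every sufficiently large $\lambda$ there is a bounded $C^\infty$ domain $\Omega\subset\R^n$, diffeomorphic to a ball, such that
\[
 \lambda_j(\Omega)=\lambda+a_j,\qquad j=1,\dots,N .
\]
If $n=2$, the same is true for $s\in(s_0,1/2)$, where $s_0<1/2$ depends on $a_1,\dots,a_N$.
\end{theorem}

The choice $a_2=\dots=a_{N-1}<a_N$ gives a second eigenvalue of multiplicity exactly $N-2$. The two theorems therefore yield the following alternative.

\begin{corollary}
Let $k\ge2$, and let $\mathfrak m_k(n,s)$ be the supremum of $\mult(\lambda_k(\Omega))$ over all bounded open sets $\Omega\subset\R^n$. Then
\[
 \mathfrak m_k(n,s)<\infty\quad\Longleftrightarrow\quad n+2s<3 .
\]
Moreover, $\mathfrak m_k(2,s)\to\infty$ as $s\uparrow1/2$.
\end{corollary}

The proof of Theorem~\ref{thm:upper} uses the interaction between the positive and negative parts of an eigenfunction $u$. If these parts are finely mixed, then $|u|$ has much less energy than $u$. When $p<3$, this gain is enough to pay for cutting $|u|$ off to a ball or an annulus. We cover $\Omega$ by $O(k)$ balls and annuli on which such a gain is impossible, and then force the mixing by $O(k)$ linear conditions on $u$. The covering is built in Section~\ref{sec:geometry}, the estimates are proved in Section~\ref{sec:stability}, and the two are combined in Section~\ref{sec:proof1}. Decompositions into annuli were used to estimate eigenvalues and indices by Korevaar \cite{Korevaar} and by Grigor'yan, Netrusov and Yau \cite{GNY}.

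For Theorem~\ref{thm:prescribe} we follow Colin de Verdi\`ere's scheme of approximating a weighted complete graph in a way that survives perturbation. Section~\ref{sec:green} states it in terms of Green operators. The new ingredient is in Section~\ref{sec:wires}: when $p\ge3$, a long row of points acts as an edge of the graph and interacts very little with the other points. Such rows may cross, even in the plane. In Section~\ref{sec:proof2} the points are turned into a domain. We end with examples and open problems.

\medskip
\noindent\emph{Notation.} We write $u_\pm=\max(\pm u,0)$, and extend functions on $\Omega$ by zero. In Sections~\ref{sec:geometry}--\ref{sec:proof1}, the positive constants $c,C$ depend only on $n,s,\Lambda$, unless we say otherwise.

\section{Geometric preliminaries}\label{sec:geometry}

\subsection{Weights and sparse families}

For $z=(\xi,r)$ and $z'=(\xi',r')$ in $\R^n\times(0,\infty)$ we define
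\[
 P_z(x)=\frac{r^{p/2}}{(r+|x-\xi|)^p},\qquad
 M_z(u)=\int_\Omega|u|P_z\dd x,\qquad
 T(z,z')=\frac{(rr')^{p/2}}{(r+r'+|\xi-\xi'|)^p}.
\]
Replacing $r$ by $2r$ changes $P_z$ by a bounded factor.

\begin{lemma}\label{lem:cells}
For every $z$ and $\delta\in(0,1)$ there is a partition of $\R^n$ into at most $C\delta^{-n}$ Borel sets such that $P_z(x)P_z(y)\le\delta^p|x-y|^{-p}$ whenever $x$ and $y$ lie in the same set.
\end{lemma}

\begin{proof}
By scaling, let $z=(0,1)$. The distance between the images of $x$ and $y$ on the unit sphere $\mathbb S^n$, under inverse stereographic projection, is
\[
 \frac{2|x-y|}{\sqrt{1+|x|^2}\sqrt{1+|y|^2}}\ge|x-y|\big(P_z(x)P_z(y)\big)^{1/p}.
\]
It suffices to divide $\mathbb S^n$ into $C\delta^{-n}$ sets of diameter at most $\delta$.
\end{proof}

A finite indexed family $z_i=(\xi_i,r_i)$ is \emph{$D$-sparse} if, for every $(\xi,r)$, at most $D$ indices satisfy $|\xi_i-\xi|\le r\le r_i\le2r$. We say \emph{sparse} when $D$ depends only on $n$. The next lemma is a standard estimate for almost diagonal matrices, cf.\ \cite{FJ}.

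\begin{lemma}\label{lem:schur}
If $(z_i)$ is $D$-sparse, the matrix $(T(z_i,z_j))$ has norm at most $CD$ on $\ell^2$.
\end{lemma}

\begin{proof}
For $R>0$, sparseness gives
\[
 \sum_{j:\,R\le r_j<2R}(r_i+r_j+|\xi_i-\xi_j|)^{-p}
 \le\frac{CD}{R^n}\int_{\R^n}\frac{\mathrm dy}{(r_i+R+|y|)^p}
 \le\frac{CD}{R^n(r_i+R)^{2s}} .
\]
Consequently
\[
 \sum_jT(z_i,z_j)\,r_j^{n/2}\le CD\,r_i^{n/2}\sum_{R\in2^{\mathbb Z}}\frac{(r_iR)^s}{(r_i+R)^{2s}}\le CD\,r_i^{n/2},
\]
and Schur's test applies.
\end{proof}

\subsection{Shells}

A \emph{shell} is a set
\[
 A=A(\xi,a,b)=\{x\in\R^n:a\le|x-\xi|\le b\},\qquad0\le a<b<\infty .
\]
It is a closed ball when $a=0$. For $t\ge1$ we put $tA=A(\xi,a/t,tb)$. The set $\Ends(A)$ consists of the \emph{outer end} $(\xi,b)$ and, if $a>0$, the \emph{inner end} $(\xi,a)$.

Let $X\subset\R^n$. If $a>0$, we say that $X$ \emph{avoids} $A$ when $X\cap2A$ is empty. If $a=0$, we say so when $X\cap2A$ has at most one point. For $H\ge1$, a pair $z'=(\xi',r')$ is \emph{$H$-anchored} in $X$ if there are two points $x',x''\in X$, called anchors, such that
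\[
 |x'-\xi'|\le Hr',\qquad|x''-\xi'|\le Hr',\qquad|x'-x''|\ge r'/H .
\]
The following estimates say that a shell interacts with its exterior only through its ends.

\begin{lemma}\label{lem:ends}
Let $A$ be a shell and $x\in A$. If $y\notin2A$, then
\begin{equation}\label{eq:ends1}
 |x-y|^{-p}\le C\sum_{e\in\Ends(A)}P_e(x)P_e(y).
\end{equation}
If $z'$ is $H$-anchored in a set that avoids $A$, then, with a constant depending also on $H$,
\begin{equation}\label{eq:ends2}
 P_{z'}(x)\le C\sum_{e\in\Ends(A)}T(z',e)P_e(x).
\end{equation}
\end{lemma}

\begin{proof}
Write $A=A(\xi,a,b)$. If $|y-\xi|>2b$, then $|x-y|\ge|y-\xi|/2$, while $P_e(x)P_e(y)\ge c|y-\xi|^{-p}$ for the outer end. If $|y-\xi|<a/2$, then $|x-y|\ge|x-\xi|/2$, while $P_e(x)P_e(y)\ge c|x-\xi|^{-p}$ for the inner end. This proves \eqref{eq:ends1}.

For \eqref{eq:ends2}, note that $|x-x'|\le H(r'+|x-\xi'|)$ for either anchor $x'$. Suppose first that some anchor satisfies $|x'-\xi|>2b$. Then $b\le|x-x'|$ and $|\xi-\xi'|\le b+|x-\xi'|$, so that
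\[
 r'+b+|\xi-\xi'|\le C(r'+|x-\xi'|).
\]
For the outer end $e$ we have $P_e(x)\ge cb^{-p/2}$, and hence $T(z',e)P_e(x)\ge cP_{z'}(x)$.

In the remaining case $a>0$, and both anchors lie in $B(\xi,a/2)$. Then $r'+|\xi-\xi'|\le Ca$, so $T(z',e)\ge c(r'/a)^{p/2}$ for the inner end $e$. Since $|x-x'|\ge(a+|x-\xi|)/4$, we also have $P_{z'}(x)\le C(r'/a)^{p/2}P_e(x)$.
\end{proof}

\subsection{A covering adapted to a finite set}

\begin{proposition}\label{prop:cover}
Let $X\subset\R^n$ be a finite set with $\#X\ge2$, such that $\dist(x,X)\le\diam X$ for all $x\in\Omega$. There is a family $\cA$ of at most $C\#X$ shells that covers $\Omega\setminus X$ and satisfies:
\begin{enumerate}
\item[(i)] $X$ avoids $8A$ for each $A\in\cA$;
\item[(ii)] the family of all ends, indexed by the pairs $(A,e)$ with $A\in\cA$ and $e\in\Ends(A)$, is sparse;
\item[(iii)] each end is $H$-anchored in $X$, with an absolute constant $H$.
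\end{enumerate}
\end{proposition}

\begin{proof}
Put $d(x)=\dist(x,X)$. We call $x\in\Omega\setminus X$ \emph{ordinary} if there are $x',x''\in X$ with
\begin{equation}\label{eq:ordinary}
 |x-x'|=d(x),\qquad d(x)/100\le|x'-x''|\le100\,d(x).
\end{equation}

\noindent\textbf{Step 1. The scales of $X$.} We use the farthest-point ordering \cite{Gonzalez}. Choose $x_1\in X$ arbitrarily. For $i\ge2$, let $x_i\in X$ be a point at maximal distance $\rho_i$ from $\{x_1,\dots,x_{i-1}\}$. With $\rho_1=\infty$, the sequence $\rho_i$ is non-increasing. We claim that, for $x',x''\in X$ at distance $t>0$, there is $i\ge2$ such that
\begin{equation}\label{eq:scales}
 t/4<\rho_i\le3t/2,\qquad|x_i-x'|\le5t/4 .
\end{equation}
Let $l$ be the last index with $\rho_l>t/4$. Every point of $X$ is within distance $t/4$ of one of $x_1,\dots,x_l$. The points so associated with $x'$ and $x''$ are distinct and at most $3t/2$ apart. The later of the two satisfies \eqref{eq:scales}.

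\smallskip
\noindent\textbf{Step 2. Balls.} Consider any family of ordinary points $\xi$ for which the balls $B(\xi,d(\xi)/100)$ are disjoint. By \eqref{eq:ordinary} and \eqref{eq:scales}, each $\xi$ has an index $i\ge2$ with $c\rho_i\le d(\xi)\le C\rho_i$ and $|\xi-x_i|\le C\rho_i$. Comparing volumes, we see that each index serves at most $C$ points. The family thus has at most $C\#X$ members.

Take a maximal such family, and put the balls $A=A(\xi,0,d(\xi)/20)$ in $\cA$. They satisfy $X\cap16A=\emptyset$. Their ends are sparse by disjointness, and anchored by \eqref{eq:ordinary}. If $x$ is ordinary, maximality gives a point $\xi$ with
\[
 100|x-\xi|\le d(x)+d(\xi)\le2d(\xi)+|x-\xi| .
\]
Hence $|x-\xi|\le d(\xi)/20$, and all the ordinary points are covered.

\smallskip
\noindent\textbf{Step 3. Shells around clusters.} A non-empty proper subset $S\subset X$ is a \emph{cluster} if
\[
 g_S:=\dist(S,X\setminus S)>400\diam S .
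\]
For each cluster fix $\xi_S\in S$, and add to $\cA$ the shell
\[
 A_S=A(\xi_S,\,20\diam S,\,g_S/20).
\]
The set $X\cap16A_S$ is empty if $\diam S>0$, and is $\{\xi_S\}$ otherwise. This gives (i). The outer end is anchored by a pair of points realising $g_S$, and the inner end by a pair realising $\diam S$.

Two clusters are disjoint or nested. Indeed, if $S$ meets $S'$, $\diam S\le\diam S'$ and $S\not\subset S'$, then $g_{S'}\le\diam S\le\diam S'$, which is impossible. It follows that there are at most $2\#X$ clusters. If $S\subsetneq S'$, then $g_S\le\diam S'$, so each radius of $A_{S'}$ is at least $400$ times the corresponding radius of $A_S$. If $S\cap S'=\emptyset$, then $|\xi_S-\xi_{S'}|\ge\max(g_S,g_{S'})$, which exceeds all four radii. Therefore the outer ends form a sparse family, and so do the inner ends. A union of three sparse families is sparse, which gives (ii).

Finally, let $x\in\Omega\setminus X$ be a point that is not ordinary. Let $d=d(x)$, let $x'\in X$ be nearest to $x$, and put $S=X\cap B(x',d/100)$. Since $\diam S<d/50$ and $\diam X\ge d$, the subset $S$ is proper. All the other points of $X$ are farther than $100d$ from $x'$, so $g_S\ge99d$ and $S$ is a cluster. As $d\le|x-\xi_S|\le2d$, we have $x\in A_S$.
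\end{proof}

\section{Stability theory on shells}\label{sec:stability}

In this section and the next we assume (H$_1$)--(H$_3$) and $p<3$. We fix $k$ and put
\[
 Q(u,v)=\cE(u,v)-\lambda_k\int_\Omega uv\dd x,\qquad E=\ker(\Ls-\lambda_k).
\]
By the min--max principle, a subspace of $\cF$ on which $Q$ is negative definite has dimension at most $k-1$.

\subsection{A cut-off whose cost depends only on the mass}

The restriction $p<3$ enters only through the next lemma. We adapt a radial cut-off to the weight by letting it vary only on good radii. A related device is used for non-uniformly elliptic equations in \cite{BS}.

\begin{lemma}\label{lem:cutoff}
Let $0\le w\in L^1(\Omega)$ and $z=(\xi,r)$. There is a Lipschitz function $\chi:\R^n\to[0,1]$, equal to $1$ for $|x-\xi|\le r$ and to $0$ for $|x-\xi|\ge2r$, such that
\[
 \iint w(x)w(y)\frac{(\chi(x)-\chi(y))^2}{|x-y|^p}\dd x\dd y\le CM_z(w)^2 .
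\]
\end{lemma}

\begin{proof}
Both sides scale in the same way, so let $z=(0,1)$ and $M=M_z(w)$. Put
\[
 \beta=\frac{p-1}2\in(0,1),\qquad h(t)=\int_{B_3}\frac{w(x)}{\big|t-|x|\big|^{\beta}}\dd x .
\]
Since $\beta<1$, we have $\int_1^2h\dd t\le CM$. Hence there is a measurable set $I\subset(1,2)$ with $|I|\ge1/2$ on which $h\le CM$. Define
\[
 \chi(x)=\frac{|I\cap(|x|,\infty)|}{|I|}.
\]
If $|x|<|y|$, then $(\chi(x)-\chi(y))^2\le4|x-y|\,|I\cap(|x|,|y|)|$. For $t\in(|x|,|y|)$, both $t-|x|$ and $|y|-t$ are at most $|x-y|$. Thus, for all $x\neq y$,
\[
 \frac{(\chi(x)-\chi(y))^2}{|x-y|^p}\le4\int_I\big|t-|x|\big|^{-\beta}\,\big|t-|y|\big|^{-\beta}\dd t .
\]
The contribution of $B_3\times B_3$ is therefore at most $4\int_Ih^2\dd t\le CM^2$. If $|y|\ge3$, the integrand vanishes unless $|x|<2$, and then $|x-y|\ge|y|/3$. This region and its symmetric image also contribute at most $CM^2$.
\end{proof}

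\subsection{Unstable shells}

Functions with disjoint supports need not be $Q$-orthogonal. We allow for this by including a margin in the definition of instability. Given $\Gamma>0$, we call a shell $A$ \emph{unstable} if some $\varphi\in\cF$, vanishing a.e.\ outside $A$, satisfies
\begin{equation}\label{eq:unstable}
 Q(\varphi)+\Gamma\sum_{e\in\Ends(A)}M_e(\varphi)^2<0 .
\end{equation}
Otherwise $A$ is \emph{stable}.

\begin{lemma}\label{lem:packing}
There is $\Gamma=\Gamma(n,s,\Lambda)$ with the following property. If $A_1,\dots,A_l$ are unstable and the shells $2A_i$ are pairwise disjoint, then $l\le k-1$.
\end{lemma}

\begin{proof}
Fix a unit vector $v$. If $(\xi,r)$ is an end of $A_i$, then $B(\xi+rv,r/2)\subset2A_i$. Comparing volumes, we see that the ends of all the $A_i$ form a sparse family. Moreover, $(\xi,r)$ is $1$-anchored in $A_i$ by the points $\xi\pm rv$, and $A_i$ avoids $A_j$ for $j\ne i$. By (H$_1$) and the two parts of Lemma~\ref{lem:ends},
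\[
 J(x,y)\le C\sum_{e\in\Ends(A_i)}\ \sum_{e'\in\Ends(A_j)}P_e(x)T(e,e')P_{e'}(y),\qquad x\in A_i\cap\Omega,\ y\in A_j\cap\Omega .
\]
Let $\varphi_i$ satisfy \eqref{eq:unstable} for $A_i$. For $i\ne j$ we have $Q(\varphi_i,\varphi_j)=-\iint\varphi_i(x)\varphi_j(y)J(x,y)\dd x\dd y$. Lemma~\ref{lem:schur} now gives
\[
 Q\Big(\sum_it_i\varphi_i\Big)\le\sum_it_i^2\Big(Q(\varphi_i)+C_0\sum_{e\in\Ends(A_i)}M_e(\varphi_i)^2\Big),\qquad t\in\R^l,
\]
with $C_0=C_0(n,s,\Lambda)$. If $\Gamma=C_0$, then $Q$ is negative definite on the span of the $\varphi_i$.
\end{proof}

We keep this value of $\Gamma$ from now on. All the unstable shells can then be detected by a small set of points.

\begin{proposition}\label{prop:pierce}
There is a set $X\subset\R^n$ with $\#X\le2(k-1)$ such that a shell $A$ is stable whenever $X$ avoids $4A$.
\end{proposition}

\begin{proof}
The outer radii of the unstable shells are bounded away from zero. Otherwise there would be functions $\varphi_j$ with $\|\varphi_j\|_{L^2}=1$, $Q(\varphi_j)<0$, and supports of measure tending to zero. They would be bounded in $\cF$ and converge weakly to zero in $L^2$, contrary to the compactness in (H$_2$).

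Start with the collection of all unstable shells. At step $i$, choose a remaining shell $A_i=A(\xi_i,a_i,b_i)$ such that $b_i$ is at most twice the infimum of the remaining outer radii. Then discard every $A$ for which $2A$ meets $2A_i$. By Lemma~\ref{lem:packing}, nothing remains after at most $k-1$ steps. Let $X$ consist of the points $x_i^\pm=\xi_i\pm b_iv$, where $v$ is a unit vector.

Let $A=A(\xi,a,b)$ be an unstable shell, discarded at step $i$. Then $b_i\le2b$, and there is a point $y\in2A\cap2A_i$. We have $|x_i^\pm-y|\le3b_i$, and so $|x_i^\pm-\xi|\le8b$. If $a=0$, both points $x_i^\pm$ belong to $8A$. If $a>0$, at least one of them does. For otherwise both lie in $B(\xi,a/8)$, so that $b_i<a/8$ and
\[
 |y-\xi|<3b_i+a/8<a/2,
\]
which contradicts $y\in2A$. In either case $X$ does not avoid $4A$.
\end{proof}

\subsection{Eigenfunctions on stable shells}

For $u\in\cF$, we record the interaction between the two signs of $u$ by the measure
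\[
 \nu_u(F)=\int_{F\cap\Omega}\int_\Omega\frac{u_+(x)\,u_-(y)}{|x-y|^p}\dd y\dd x .
\]
It is finite, since $4u_+(x)u_-(y)\le(u(x)-u(y))^2$.

\begin{proposition}\label{prop:mixing}
If $u\in E$ and $2A$ is stable, then
\[
 \nu_u(A)\le C\sum_{e\in\Ends(A)}M_e(u)^2 .
\]
\end{proposition}

\begin{proof}
Let $A=A(\xi,a,b)$. Apply Lemma~\ref{lem:cutoff} with $w=|u|$ at $(\xi,b)$ and at $(\xi,a/2)$, obtaining $\chi_1$ and $\chi_0$ respectively. If $a=0$, take $\chi_0=0$. The function $\chi=\chi_1-\chi_0$ takes values in $[0,1]$, equals $1$ on $A$, and vanishes outside $2A$.

By (H$_3$), both $\chi|u|$ and $\chi^2u$ belong to $\cF$, and $Q(u,\chi^2u)=0$. We subtract this equality from $Q(\chi|u|)$, as in the ground state representation \cite{FLS}. The terms of order zero cancel, and we get
\[
 Q(\chi|u|)=\frac12\iint\Big[u(x)u(y)\big(\chi(x)^2+\chi(y)^2\big)-2|u(x)u(y)|\chi(x)\chi(y)\Big]J\dd x\dd y .
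\]
Since $|u(x)u(y)|-u(x)u(y)=2u_+(x)u_-(y)+2u_-(x)u_+(y)$, this becomes
\begin{align*}
 Q(\chi|u|)={}&\frac12\iint|u(x)u(y)|\big(\chi(x)-\chi(y)\big)^2J\dd x\dd y\\
 &-2\iint u_+(x)u_-(y)\big(\chi(x)^2+\chi(y)^2\big)J\dd x\dd y\\
 \le{}&C\sum_{e\in\Ends(A)}M_e(u)^2-2\Lambda^{-1}\nu_u(A).
\end{align*}
On the other hand, the stability of $2A$ gives
\[
 Q(\chi|u|)\ge-\Gamma\sum_{e\in\Ends(2A)}M_e(u)^2\ge-C\sum_{e\in\Ends(A)}M_e(u)^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:proof1}

\noindent\textbf{Step 1. The covering.} Take the set $X$ of Proposition~\ref{prop:pierce}. Add to it a point of $\Omega$, and a second point at distance $\diam\Omega$ from that one. The enlarged set keeps the property in Proposition~\ref{prop:pierce}, has at most $2k$ points, and satisfies the assumptions of Proposition~\ref{prop:cover}. Let $\cA$ be the resulting covering, and let
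\[
 Z=\{(A,e):A\in\cA,\ e\in\Ends(A)\},\qquad\#Z\le Ck .
\]
For each $A\in\cA$ the set $X$ avoids $8A$, so $2A$ is stable. By Proposition~\ref{prop:mixing},
\begin{equation}\label{eq:first}
 \nu_u(\Omega)\le\sum_{A\in\cA}\nu_u(A)\le C_1\sum_{(A,e)\in Z}M_e(u)^2\qquad\text{for all }u\in E .
\end{equation}
Note that the covering does not depend on $u$.

\smallskip
\noindent\textbf{Step 2. The linear conditions.} Partition $\Omega\setminus X$ into Borel sets $\Omega_A\subset A$, $A\in\cA$. Let $\delta\in(0,1)$. For each $(A,e)\in Z$, divide $\Omega_A$ into at most $C\delta^{-n}$ sets $F$ by Lemma~\ref{lem:cells} with $z=e$, and require that
\begin{equation}\label{eq:conditions}
 \int_FuP_e\dd x=0\qquad\text{for each of these sets.}
\end{equation}
These are at most $C\delta^{-n}k$ linear conditions. Suppose that $u\in E$ satisfies all of them. Then
\[
 \Big(\int_F|u|P_e\dd x\Big)^2=4\int_F\int_Fu_+(x)u_-(y)P_e(x)P_e(y)\dd x\dd y\le4\delta^p\nu_u(F).
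\]
Put $m_{A,e}=\int_{\Omega_A}|u|P_e\dd x$. The Cauchy--Schwarz inequality gives $m_{A,e}^2\le C\delta^{p-n}\nu_u(\Omega_A)$. Since the sets $\Omega_A$ are disjoint and each shell has at most two ends,
\begin{equation}\label{eq:local}
 \sum_{(A,e)\in Z}m_{A,e}^2\le C\delta^{2s}\nu_u(\Omega).
\end{equation}

\smallskip
\noindent\textbf{Step 3. Conclusion.} Every end $z$ of a shell of $\cA$ is anchored in $X$, and $X$ avoids every shell of $\cA$. By \eqref{eq:ends2},
\[
 M_z(u)=\sum_{A\in\cA}\int_{\Omega_A}|u|P_z\dd x\le C\sum_{(A,e)\in Z}T(z,e)\,m_{A,e}.
\]
The ends form a sparse family. Hence Lemma~\ref{lem:schur}, \eqref{eq:local} and \eqref{eq:first} yield
\[
 \sum_{(A,e)\in Z}M_e(u)^2\le C_2\delta^{2s}\nu_u(\Omega)\le C_1C_2\delta^{2s}\sum_{(A,e)\in Z}M_e(u)^2 .
\]
Choose $\delta=\delta(n,s,\Lambda)$ so that $C_1C_2\delta^{2s}<1$. Then every $M_e(u)$ vanishes, and $u=0$ because $P_e>0$. Thus $\dim E$ is at most the number of conditions \eqref{eq:conditions}, which is bounded by $Ck$. \qed

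\section{Approximation of Green operators}\label{sec:green}

We turn to Theorem~\ref{thm:prescribe}. In Sections~\ref{sec:green}--\ref{sec:proof2} we have $n\ge2$, and $\cE$ is the form \eqref{eq:RFL}.

\subsection{A convergence criterion}

We consider closed quadratic forms $q$ on a Hilbert space $\cH$. They need not be densely defined, and they take the value $+\infty$ off their domains. We call $q$ \emph{coercive} if $q\ge c\|\cdot\|^2$ for some $c>0$. Its \emph{Green operator} $\cG$ then sends $f\in\cH$ to the minimiser of $q(u)-2\langle f,u\rangle$. It is self-adjoint, and its non-zero eigenvalues are the reciprocals of the eigenvalues of $q$. We use a known compact version of Mosco convergence \cite{Mosco,KS}, and include the short proof.

\begin{lemma}\label{lem:mosco}
Let $q_j$ be closed forms with a common lower bound, and let $q$ be a coercive closed form with compact Green operator $\cG$. Assume that:
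\begin{enumerate}
\item[(a)] if $\|u_j\|$ and $q_j(u_j)$ are bounded along a subsequence, then along a further subsequence $u_j\to u$ strongly and $q(u)\le\liminf q_j(u_j)$;
\item[(b)] every $v$ in a core of $q$ is the strong limit of a sequence $v_j$ with $q_j(v_j)\to q(v)$.
\end{enumerate}
Then $q_j$ is coercive for large $j$, and its Green operator $\cG_j$ converges to $\cG$ in norm.
\end{lemma}

\begin{proof}
If $q\ge2c\|\cdot\|^2$, then (a) shows by contradiction that $q_j\ge c\|\cdot\|^2$ for large $j$. Let $f_j\rightharpoonup f$ along a subsequence, and put $u_j=\cG_jf_j$. Both $\|u_j\|$ and $q_j(u_j)=\langle f_j,u_j\rangle$ are bounded. By (a), (b) and the minimality of $u_j$, a further subsequence converges to some $u$ such that
\[
 q(u)-2\langle f,u\rangle\le q(v)-2\langle f,v\rangle
\]
for all $v$ in the core. Hence $u=\cG f$. As $\cG$ is compact, $(\cG_j-\cG)f_j\to0$ along that subsequence. Since every bounded sequence has a weakly convergent subsequence, $\|\cG_j-\cG\|\to0$.
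\end{proof}

\subsection{Models of a family of matrices}

Put $\mu_j=1+a_j$. Let $\Pi_j$ be the orthogonal projection of $\R^N$ onto $\{x:x_j=\dots=x_N\}$. These subspaces are nested and have dimension $j$. Therefore
\[
 \theta_0=\mu_N\,\mathrm{Id}-\sum_{j=1}^{N-1}(\mu_{j+1}-\mu_j)\Pi_j
\]
has eigenvalues $\mu_1,\dots,\mu_N$. Each $\Pi_j$ has non-negative entries, those of $\Pi_1$ equal $1/N$, and $\mu_2>\mu_1$. So all the off-diagonal entries of $\theta_0$ are negative. Fix $\kappa>0$ and a closed ball $\cB$ centred at $\theta_0$ in the space of symmetric matrices, such that every $\theta\in\cB$ is positive definite and satisfies $\theta_{ij}\le-\kappa$ for $i\ne j$.

An \emph{$\eta$-model} is a family $(q_\theta)_{\theta\in\cB}$ of coercive closed forms on a Hilbert space $\cH$, whose Green operators $\cG_\theta$ are compact, depend continuously on $\theta$ in norm, and satisfy
\begin{equation}\label{eq:model}
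 \max_{\theta\in\cB}\big\|\cG_\theta-I_\theta\,\theta^{-1}I_\theta^*\big\|<\eta
\end{equation}
for some continuous family of linear isometries $I_\theta:\R^N\to\cH$. The following is the stability argument of Colin de Verdi\`ere \cite{CdV86,CdV87}.

\begin{lemma}\label{lem:brouwer}
There is $\eta>0$, depending only on $\cB$, such that every $\eta$-model contains a form whose first $N$ eigenvalues are $\mu_1,\dots,\mu_N$.
\end{lemma}

\begin{proof}
Let $c>0$ be a lower bound for the eigenvalues of $\theta^{-1}$, $\theta\in\cB$. If $\eta<c/4$, then $\cG_\theta$ has exactly $N$ eigenvalues above $3c/4$, and the rest of its spectrum lies below $c/4$. The spectral projection $S_\theta$ for these $N$ eigenvalues is continuous in $\theta$. By the resolvent formula, $\|S_\theta-I_\theta I_\theta^*\|\le C\eta$, where $C$ depends only on $\cB$. For small $\eta$, the map
\[
 R_\theta=S_\theta I_\theta\,(I_\theta^*S_\theta I_\theta)^{-1/2}
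\]
is an isometry from $\R^N$ onto the range of $S_\theta$, and $\|R_\theta-I_\theta\|\le C\eta$. The symmetric matrix $\Phi(\theta)=(R_\theta^*\cG_\theta R_\theta)^{-1}$ is continuous in $\theta$ and satisfies $\|\Phi(\theta)-\theta\|\le C\eta$. Its eigenvalues are the first $N$ eigenvalues of $q_\theta$. If $\eta$ is small, $\theta\mapsto\theta_0+\theta-\Phi(\theta)$ maps $\cB$ into itself. By Brouwer's theorem, $\Phi(\theta)=\theta_0$ for some $\theta$.
\end{proof}

We fix this $\eta$. New models will be obtained from old ones by the following \emph{replacement principle}. Let $(q_\theta)$ be an $\eta$-model, and suppose that Lemma~\ref{lem:mosco} applies to $q_{j,\theta_j}$ and $q_\theta$ whenever $\theta_j\to\theta$ in $\cB$. By compactness of $\cB$, the Green operators converge uniformly in $\theta$. As \eqref{eq:model} is strict, $(q_{j,\theta})$ is an $\eta$-model for large $j$, provided that its Green operators are compact and continuous in $\theta$.

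\section{A discrete model}\label{sec:wires}

Throughout this section $p\ge3$. The aim is a model made of matrices whose off-diagonal entries are dictated by the kernel $K$, so that only the diagonal depends on $\theta$.

\begin{theorem}\label{thm:discrete}
There are a finite set $Y\subset\R^n$ and continuous functions $D_y:\cB\to\R$, $y\in Y$, such that the forms
\begin{equation}\label{eq:discrete}
 \sum_{y\in Y}D_y(\theta)x_y^2-\sum_{\substack{y,y'\in Y\\y\ne y'}}K(y-y')x_yx_{y'},\qquad x\in\R^Y,
\end{equation}
are an $\eta$-model.
\end{theorem}

\subsection{The conductance of a row of points}

Fix distinct points $a,b\in\R^n$, and put $K_0=K(b-a)$. For an integer $m\ge2$, let $y_i=a+\frac im(b-a)$, $0\le i\le m$. Given $t>0$, put $w_0=w_m=1$ and $w_i=t$ for $0<i<m$. For $f=(f_0,\dots,f_m)$ define
\[
 W_{m,t}(f)=\sum_{\substack{0\le i<j\le m\\(i,j)\ne(0,m)}}w_iw_jK(y_i-y_j)(f_i-f_j)^2 .
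\]
Keeping only the terms with $i=0$, we see that $W_{m,t}(f)\ge K_0t\sum_{0<j<m}(f_j-f_0)^2$. Hence
\begin{equation}\label{eq:l1}
 \sum_{0<j<m}|tf_j|\le mt\,|f_0|+\big(mt\,W_{m,t}(f)/K_0\big)^{1/2}.
\end{equation}
The next lemma shows that the row can have any given conductance while its total interior weight, which is less than $mt$, is arbitrarily small. It is the only place where $p\ge3$ is used.

\begin{lemma}\label{lem:wire}
For each $c>0$ there is a unique $t=t_m(c)>0$ such that
\begin{equation}\label{eq:conductance}
 \min_{f_1,\dots,f_{m-1}}W_{m,t}(f)=c\,(f_0-f_m)^2\qquad\text{for all }f_0,f_m\in\R .
\end{equation}
It is continuous and increasing in $c$, and $m\,t_m(c)\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Let $\sigma_m(t)>0$ be the minimum for $f_0=0$ and $f_m=1$. Each weight $w_iw_j$ equals $t$ or $t^2$. Thus, for $t'>t$,
\[
 (t'/t)\,\sigma_m(t)\le\sigma_m(t')\le(t'/t)^2\sigma_m(t).
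\]
So $\sigma_m$ is an increasing homeomorphism of $(0,\infty)$, and $t_m=\sigma_m^{-1}$. It remains to prove that $\sigma_m(\tau/m)\to\infty$ for every fixed $\tau>0$.

Let $t=\tau/m$, $f_0=0$ and $f_m=1$, with $m$ large. As $p\ge3$, we have $K(y_i-y_j)\ge K_0(m/|i-j|)^3$. If $|f_i|>1/4$ or $|1-f_{m-i}|>1/4$ for some $1\le i\le m^{1/3}$, a single term gives $W_{m,t}(f)\ge\tau K_0m/16$. Otherwise, for each integer $1\le l\le m^{1/3}$,
\[
 \sum_{i=1}^{m-1-l}(f_{i+l}-f_i)=\sum_{i=m-l}^{m-1}f_i-\sum_{i=1}^lf_i\ge\frac l2 .
\]
The sum of the squares of these differences is then at least $l^2/(4m)$. Adding over $l$, we get
\[
 W_{m,t}(f)\ge\sum_{l\le m^{1/3}}\frac{\tau^2}{m^2}\,K_0\frac{m^3}{l^3}\,\frac{l^2}{4m}
 =\frac{\tau^2K_0}4\sum_{l\le m^{1/3}}\frac1l .
\]
Both lower bounds tend to infinity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:discrete}}

Choose points $b_1,\dots,b_N\in\R^n$, no three of them collinear, so far apart that $K(b_i-b_j)<\kappa$ for $i\neq j$. Then
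\[
 c_{ij}(\theta):=-\theta_{ij}-K(b_i-b_j)>0\qquad\text{on }\cB .
\]
For a set $\cR$ of pairs $\{i,j\}$ and a finite set $Y$ containing all the $b_i$, consider forms
\begin{equation}\label{eq:hybrid}
 q_\theta(x)=\sum_{y\in Y}D_y(\theta)x_y^2-\sum_{y\ne y'}K(y-y')x_yx_{y'}
 +\sum_{\{i,j\}\in\cR}c_{ij}(\theta)(x_{b_i}-x_{b_j})^2
\end{equation}
with continuous $D_y$. If $Y=\{b_1,\dots,b_N\}$ and $\cR$ contains all the pairs, a suitable choice of the $D_y$ gives $q_\theta(x)=\langle\theta x,x\rangle$. This is an $\eta$-model. We remove the pairs from $\cR$ one at a time. At each stage, the additional points of $Y$ lie on the segments $[b_i,b_j]$ of the pairs already removed.

\smallskip
\noindent\textbf{Step 1. Replacing one edge.} Suppose that \eqref{eq:hybrid} is an $\eta$-model, and let $c(\theta)(x_a-x_b)^2$ be a term of its last sum. The open segment $(a,b)$ contains no $b_i$, and we shall arrange that it contains no point of $Y$. Add the points $y_1,\dots,y_{m-1}$ of the row from $a$ to $b$, with $m$ a large prime. The other segments cross $(a,b)$ in finitely many points, and each such point belongs to the row for at most one prime $m$. So, for large $m$, the new points lie on no other segment. This keeps the required property for the later stages.

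Let $t=t_m(c(\theta))$. Given a vector $x$ on the enlarged set, put $f_0=x_a$, $f_m=x_b$, and $f_i=x_{y_i}/t$ for $0<i<m$. Define
\[
 q_{m,\theta}(x)=q_\theta(x|_Y)-c(\theta)(x_a-x_b)^2+W_{m,t}(f)-B_m(x),
\]
where
\[
 B_m(x)=2\sum_{y\in Y\setminus\{a,b\}}\ \sum_{0<i<m}K(y-y_i)\,x_yx_{y_i}.
\]
In the variables $x$, the mixed terms of $W_{m,t}$ are $-2K(y_i-y_j)x_{y_i}x_{y_j}$. Hence $q_{m,\theta}$ is again of the form \eqref{eq:hybrid}, with a continuous diagonal and one pair fewer in $\cR$.

\smallskip
\noindent\textbf{Step 2. Convergence.} We regard all these forms as forms on $\ell^2$ of the countable set consisting of $Y$ and all the rows, equal to $+\infty$ on vectors that are not supported on their own points. By Lemma~\ref{lem:wire}, $mt\to0$ uniformly in $\theta$. The points of $Y\setminus\{a,b\}$ are at positive distance from $[a,b]$. Therefore \eqref{eq:l1} gives
\begin{equation}\label{eq:small}
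 \Big(\sum_{0<i<m}|x_{y_i}|\Big)^2+|B_m(x)|\le o(1)\big(\|x\|^2+W_{m,t}(f)\big)
\end{equation}
as $m\to\infty$, uniformly in $x$ and $\theta$. In particular, the forms $q_{m,\theta}$ have a common lower bound for large $m$.

Let $\theta_m\to\theta$. If $\|x^m\|$ and $q_{m,\theta_m}(x^m)$ are bounded, then so are the corresponding values of $W_{m,t}$. By \eqref{eq:small}, the part of $x^m$ carried by the new points tends to zero in $\ell^2$, and $B_m(x^m)\to0$. A subsequence of $x^m|_Y$ converges, and $W_{m,t}\ge c(\theta_m)(x^m_a-x^m_b)^2$ by \eqref{eq:conductance}. This proves condition (a) of Lemma~\ref{lem:mosco}. For (b), extend $x\in\R^Y$ by means of the minimiser in \eqref{eq:conductance}, and use \eqref{eq:small} again.

By the replacement principle, $(q_{m,\theta})$ is an $\eta$-model for a large prime $m$. After $N(N-1)/2$ stages, $\cR$ is empty. \qed

\section{Proof of Theorem~\ref{thm:prescribe}}\label{sec:proof2}

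If $p\ge3$, take the model \eqref{eq:discrete}. If $n=2$ and $s<1/2$, take the set $Y$ and the functions $D_y$ constructed for $s=1/2$. The finitely many numbers $K(y-y')$ depend continuously on $s$, so \eqref{eq:discrete} is still an $\eta$-model when $s$ is close enough to $1/2$. The rest of the argument works for every $s\in(0,1)$.

\smallskip
\noindent\textbf{Step 1. From points to balls.} We realise \eqref{eq:discrete} as the interaction matrix of a system of small balls, in the manner of multiple-well problems \cite{HS}. Let $\lambda_*$ be the first eigenvalue of the unit ball $B_1$. It is simple and has a positive eigenfunction $\phi$, which we normalise in $L^2$. For small $\ee>0$ put
\[
 \omega=\int_{B_1}\phi\dd x,\qquad\gamma=\omega^2\ee^n,
\]
and define radii $\rho_y=\rho_y(\theta,\ee)$ by
\begin{equation}\label{eq:radii}
 \lambda_*\rho_y^{-2s}=\lambda_*\ee^{-2s}+\gamma D_y(\theta).
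\end{equation}
Then $\rho_y/\ee\to1$ as $\ee\to0$, uniformly in $\theta$. For a bounded open set $O$, consider on $L^2(\R^n)$ the form
\[
 q^O(u)=\gamma^{-1}\big(\cE(u)-\lambda_*\ee^{-2s}\|u\|_{L^2}^2\big),\qquad u\in H^s(\R^n),\quad u=0\text{ a.e. outside }O .
\]
Let $U_\theta=\bigcup_{y\in Y}B(y,\rho_y)$. We identify $L^2(U_\theta)$ isometrically with the fixed space $L^2(B_1)^Y$ by writing $u(x)=\sum_y\rho_y^{-n/2}v_y((x-y)/\rho_y)$. By scaling and \eqref{eq:radii},
\begin{align*}
 q^{U_\theta}(u)={}&\sum_y\frac{\cE(v_y)-\lambda_*\|v_y\|^2}{\gamma\rho_y^{2s}}+\sum_yD_y(\theta)\|v_y\|^2\\
 &-\sum_{y\ne y'}\frac{(\rho_y\rho_{y'})^{n/2}}{\gamma}\int_{B_1}\int_{B_1}v_y(\xi)v_{y'}(\xi')K(y-y'+\rho_y\xi-\rho_{y'}\xi')\dd\xi\dd\xi' .
\end{align*}
As $\ee\to0$, the last sum converges in the norm of bounded forms, uniformly in $\theta$, to
\[
 \omega^{-2}\sum_{y\ne y'}K(y-y')\int_{B_1}v_y\int_{B_1}v_{y'}.
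\]
The first sum vanishes when each $v_y$ is a multiple of $\phi$. In general it is at least
\[
 c\,\ee^{-p}\sum_y\|v_y-\langle v_y,\phi\rangle\phi\|^2,
\]
because $\lambda_*$ is simple. Hence the forms have a common lower bound, and conditions (a) and (b) of Lemma~\ref{lem:mosco} hold along any sequences $\ee_j\to0$ and $\theta_j\to\theta$. The limit form is \eqref{eq:discrete}, on the subspace of vectors $(x_y\phi)_{y\in Y}$.

Return now to $L^2(\R^n)$, with $\ee$ fixed. The isometries in \eqref{eq:model} remain continuous in $\theta$, since dilations are strongly continuous. The Green operators are compact, because bounded subsets of $H^s(\R^n)$ with supports in a fixed ball are precompact in $L^2$ \cite{DPV}. They are continuous in $\theta$ by Lemma~\ref{lem:mosco}. Here (a) follows from the same compactness and the lower semicontinuity of $\cE$. Condition (b) holds with constant sequences, since $C_c^\infty(O)$ is a core of $q^O$ for every smooth bounded $O$ \cite{FSV}. We conclude that $(q^{U_\theta})$ is an $\eta$-model for \emph{every} sufficiently small $\ee$.

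\smallskip
\noindent\textbf{Step 2. Connecting the balls.} Order $Y$ by a linear functional that is injective on $Y$, and join consecutive points by segments. Let $\Sigma$ be the union of these segments and of the closed balls $\overline{B(y,\ee)}$. For small $\ee$, which we now fix, $\Sigma$ is a simple chain of disjoint balls joined by segments. Enlarge the balls slightly, thicken the segments to thin cylinders, and round off the corners. This gives smooth domains $O_j\supset\Sigma$, diffeomorphic to a ball and contained in the $1/j$-neighbourhood of $\Sigma$.

Let $\zeta\in C_c^\infty(B_2)$ be equal to $1$ on $B_1$. Since $\rho_y/\ee$ is close to $1$, the maps
\[
 \Psi_\theta(x)=x+\sum_{y\in Y}\Big(\frac{\rho_y}\ee-1\Big)\,\zeta\Big(\frac{x-y}\ee\Big)(x-y)
\]
are smooth diffeomorphisms of $\R^n$. They depend continuously on $\theta$, and send $B(y,\ee)$ onto $B(y,\rho_y)$. Put $\Omega_{j,\theta}=\Psi_\theta(O_j)$.

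Let $\theta_j\to\theta$. A sequence $u_j$ with $\|u_j\|$ and $q^{\Omega_{j,\theta_j}}(u_j)$ bounded is precompact in $L^2$. Each of its limits vanishes a.e.\ outside $\Psi_\theta(\Sigma)$, and this set differs from $U_\theta$ by a null set. Together with lower semicontinuity, this gives (a) with limit form $q^{U_\theta}$. Each function in $C_c^\infty(U_\theta)$ is supported in $\Omega_{j,\theta_j}$ for large $j$, which gives (b). For fixed large $j$, compactness and continuity of the Green operators follow as in Step~1. Thus $(q^{\Omega_{j,\theta}})$ is an $\eta$-model for some $j$.

\smallskip
\noindent\textbf{Step 3. Exact eigenvalues.} By Lemma~\ref{lem:brouwer}, there is $\theta\in\cB$ such that
\[
 \lambda_i(\Omega_{j,\theta})=\lambda_*\ee^{-2s}+\gamma(1+a_i),\qquad i=1,\dots,N .
\]
The dilated domain $\Omega=\gamma^{1/(2s)}\Omega_{j,\theta}$ therefore satisfies
\[
 \lambda_i(\Omega)=\lambda+a_i,\qquad\text{where }\lambda=1+\lambda_*\omega^{-2}\ee^{-p}.
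\]
Every sufficiently small $\ee$ is allowed, so every sufficiently large $\lambda$ occurs. \qed

\section{Examples of operators \texorpdfstring{$\Ls$}{L}}\label{sec:examples}

\subsection{Restricted fractional Laplacian}

Let $\Omega$ be any bounded open set, and let $V_0\in L^\infty(\Omega)$. The operator $(-\Delta)^s+V_0$ with zero exterior condition corresponds to \eqref{eq:form} with
\[
 J(x,y)=K(x-y),\qquad V(x)=V_0(x)+\int_{\R^n\setminus\Omega}K(x-y)\dd y .
\]
Hypothesis (H$_1$) is clear, and (H$_2$) follows from the compactness recalled in Section~\ref{sec:proof2}. The space $H^s(\R^n)$ is preserved by taking absolute values and by bounded Lipschitz multipliers, which gives (H$_3$). So the constant in Theorem~\ref{thm:upper} depends only on $n$ and $s$.

\subsection{Censored fractional Laplacian}

Let $\Omega$ be a bounded Lipschitz domain, $J(x,y)=K(x-y)$ and $V\in L^\infty(\Omega)$. Taking for $\cF$ the closure of $C_c^\infty(\Omega)$ in $H^s(\Omega)$ gives the censored, or regional, operator. Taking $\cF=H^s(\Omega)$ gives its Neumann version. The embedding $H^s(\Omega)\subset L^2(\Omega)$ is compact \cite{DPV}, and the other hypotheses hold as before. Theorem~\ref{thm:upper} applies to both operators, with a constant that does not depend on the Lipschitz character of $\Omega$.

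\subsection{Spectral fractional Laplacian}

The $s$-th power of the Dirichlet Laplacian lies outside our class, because its jump kernel degenerates at the boundary. Its multiplicities are those of the Laplacian. In a simply connected plane domain they obey Cheng's bound for every $s$. The transition at $s=1/2$ thus distinguishes the restricted operator from the spectral one.

\section{Comments and open problems}

\begin{itemize}
\item Theorem~\ref{thm:upper} bounds the nullity by the Morse index. Let $n+2s<3$, and let $u$ be a bounded solution of $(-\Delta)^su=g(u)$ in $\Omega$, vanishing outside $\Omega$, with $g\in C^1(\R)$. If $u$ has Morse index $i$, the kernel of $(-\Delta)^s-g'(u)$ has dimension at most $C(n,s)(i+1)$.

\item The constant in Theorem~\ref{thm:upper} is not sharp. For $n=2$ the best constant tends to infinity as $s\uparrow1/2$. We do not know the rate, nor the value of $\mathfrak m_2(2,s)$ for any $s<1/2$.

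\item We do not know whether the linear growth in $k$ is optimal when $n+2s<3$.

\item The domains of Theorem~\ref{thm:prescribe} have very thin necks. For $n=2$ and $s\ge1/2$, it remains to decide whether the multiplicity of $\lambda_2$ is bounded among convex domains.
\end{itemize}

\end{document}
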